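\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\CA{{\mathcal A}}
\def\CB{{\mathcal B}}
\def\CH{{\mathcal H}}
\def\CM{{\mathcal M}}
\def\CO{{\mathcal O}}
\def\CP{{\mathcal P}}
\def\CT{{\mathcal T}}
\def\CZ{{\mathcal Z}}
\def\BQ{{\mathbf Q}}
\def\BR{{\mathbf R}}
\def\BZ{{\mathbf Z}}
\def\Bo{{\mathbf o}}
\def\Bs{{\mathbf s}}
\def\Bt{{\mathbf t}}
\def\Bv{{\mathbf v}}
\def\Bw{{\mathbf w}}
\def\eps{\varepsilon}
\def\Hom{\operatorname{Hom}\nolimits}
\def\Ind{\operatorname{Ind}\nolimits}
\def\Res{\operatorname{Res}\nolimits}
\def\Pic{\operatorname{Pic}\nolimits}
\def\id{\operatorname{id}\nolimits}
\def\tr{\operatorname{tr}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{The $2$-braid group of a set of reflections}
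\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A reflection $s$ of a vector space $V$ gives an invertible complex
$F_s=(A\otimes_{A^s}A\to A)$ of bimodules over $A=k[V]$. Rouquier studied these
complexes for the simple reflections of a Coxeter group $W$, acting faithfully
on its reflection representation, with the finite numbers $2m_{st}$ invertible
in $k$. He proved that they generate a strict monoidal category $\CB_W$ whose
decategorification is a quotient of the braid group $B_W$, and he conjectured
that it is $B_W$ itself \cite[Theorem 3.7 and Conjecture 3.8]{Rou}.

\smallskip
We show that the braid relations are the only relations between the $F_s$ in
three settings:
\begin{enumerate}
\item[(i)] the setting of that conjecture
\item[(ii)] the Hecke category of any realization of $W$, over any field
\item[(iii)] \emph{any set} $S$ of orthogonal or unitary reflections, in
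characteristic not $2$, with all morphisms of graded bimodules allowed.
\end{enumerate}

The main result is (iii) (Theorem \ref{main}), and we deduce the other two from
it. It says that the $F_s$ generate the Artin group whose labels $m_{st}$ are
the orders of the products $st$. No other relation between the reflections
lifts to the complexes. For instance, the three transpositions of
$\mathfrak S_3$ give the braid group of type $\tilde A_2$. It follows that
$W$ need not act faithfully in Rouquier's construction: one obtains $B_W$
exactly when the standard parabolic subgroups of rank two act faithfully. We
also determine the kernel of Thiel's categorification of the virtual braid
groups \cite{Th}. We do not know whether (iii) holds for all sets of
reflections in $GL(V)$ (cf Remark \ref{open}).

\smallskip
Rouquier's conjecture follows from \cite{KS} in type $A$ and from \cite{BT} in
types $ADE$, and Jensen proved it in finite type \cite{Je}. The first two
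proofs use actions on zigzag algebras, which Heng and Licata extended to all
Coxeter groups \cite{HL}. A recent preprint of OpenAI \cite{O2} shows, for a
variant of that action and every Artin group of finite rank, that a family of
framing projectives has a prescribed standard parabolic subgroup as stabilizer.
This is the kind of input needed for (i) in characteristic $0$, and we claim no
novelty for that case. The new difficulty in (iii) is that the bimodules do not
form a Hecke category. They have extra morphisms and extra summands, and little
is known about them beyond type $A_2$ \cite{GT}.

\smallskip
In \S\ref{twists}, we prove a version of the stabilizer theorem of \cite{O2}
for the zigzag category of an infinite tree, over any field. The frame, the
weighted multiplicities and the lowering of paths by a harmonic height are as in
\cite{O1,O2}. We give a complete proof, which looks only at the top cohomology
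of a complex.

In \S\ref{refl}, we use traces to construct a quotient of the category of
bimodules, and we compare it with the zigzag category. This proves (iii). The
consequences, including (i) and (ii), are in \S\ref{appl}.

\section{Spherical twists}
\label{twists}

In this section, $k$ is any field and $(W,S)$ is a Coxeter system with $S$
finite.

\subsection{A braid group action}
\subsubsection{}
\label{notation}
Let $B$ be the braid group, $B^+$ its positive monoid and $\Bw\in B^+$ the lift
of $w\in W$. We view $B$ as a graph, with an edge labelled $s$ between $\beta$
and $\Bs\beta$. For $K\subset S$, the subgroup $B_K$ generated by the $\Bs$,
$s\in K$, is the braid group of $W_K$ \cite{vdL}. We call $K$ \emph{spherical}
if $W_K$ is finite. In that case, $B_K$ is the group of left and of right
fractions of $B_K^+$, least common multiples exist in $B_K^+$, and that of the
generators is the lift $\Delta_K$ of the longest element \cite{BS}.

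For $s\ne t$, put $c_{st}=2\cos(\pi/m_{st})$. Let $(e_s)$ be the basis of
$\BR^S$. We order vectors coordinatewise and put
$$(\Lambda z)_s=\sum_{t\ne s}c_{st}z_t-2z_s.$$
The group $W$ acts by $sz=z+(\Lambda z)_se_s$. We call $z$ \emph{subharmonic}
if $\Lambda z\ge0$, and \emph{harmonic on $K$} if $\Lambda z$ vanishes on $K$.

Recall that $K$ is spherical if and only if the submatrix $\Lambda_K$ is
negative definite \cite[V, \S4]{Bou}. If $K$ is connected and not spherical,
then $\Lambda_K$ has a positive eigenvector with eigenvalue $\mu\ge0$. If
$\mu=0$, then $K$ is affine and its proper subsets are spherical. In
particular, a subset of $S$ is spherical if and only if it does not contain the
support of any non-zero subharmonic vector $\ge0$.

\subsubsection{}
Fix $o\in S$. We build a tree $\Gamma$ whose vertices $x$ have a colour in $S$
and a weight $\omega(x)$. Start with a vertex $x_o$ of colour $o$ and weight
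$1$. Whenever a vertex $x$ of colour $s$ does not yet lie on an
\emph{$\{s,t\}$-string}, where $t\ne s$, attach one. This is a path
$x=x_1,x_2,\ldots,x_{m-1}$ with $m=m_{st}$, with alternating colours
$s,t,s,\ldots$ and weights
$$\omega(x_j)=\omega(x)\frac{\sin(j\pi/m)}{\sin(\pi/m)}.$$
For $m=\infty$, it is a ray and $\omega(x_j)=j\omega(x)$.

In the resulting tree, a vertex $x$ of colour $s$ lies on exactly one
$\{s,t\}$-string for each $t\ne s$, and its neighbours of colour $t$ have total
weight $c_{st}\omega(x)$. The factors above are at least $1$, and they are
integers with finitely many exceptions. So, sums of weights take only finitely
many values below any given bound.

\subsubsection{}
Let $\CZ$ be the zigzag category of $\Gamma$ \cite{KS,HK}. Its objects are the
finite direct sums of objects $P_x(j)$, where $(j)$ is a grading shift. The
graded morphisms between the $P_x$ have as a basis the identities, maps
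$b_{yx}:P_x\to P_y$ of degree $1$ for adjacent $x,y$, and maps
$\ell_x:P_x\to P_x$ of degree $2$. We have $b_{xy}b_{yx}=\ell_x$, and all other
products of two basis elements of positive degree vanish.

On $\CT=K^b(\CZ)$, consider the functor
$$T_s(X)=\operatorname{cone}\Bigl(\bigoplus_{x\text{ of colour }s}
P_x\otimes\Hom^\bullet(P_x,X)\to X\Bigr).$$
It is the product of the commuting spherical twists at the vertices of colour
$s$, of which finitely many move a given object. These twists are invertible
and satisfy the simply laced braid relations of $\Gamma$ \cite{KS,HK}. On a
string with $m-1$ vertices, each of the two alternating words of length $m$
unfolds to a reduced expression of the longest element of $\mathfrak S_m$.
Hence the $T_s$ satisfy the relations of $B$ on isomorphism classes of objects.

We let $\Bs$ act by $T_s^{-1}$.

\subsubsection{}
The \emph{level} of a summand $P_x(-j)$ in cohomological degree $i$ is $i+j$.
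The levels in minimal complexes define the usual bounded $t$-structure on
$\CT$, with cohomology functors $H^n$. Its heart $\CA$ is the category of
linear complexes. It has finite length and its simple objects are the
$P_x(-j)[j]$. The composition factors of $H^n(X)$ correspond to the summands of
level $n$ in the minimal complex of $X$.

We write $\CA_K$ for the Serre subcategory of objects with colours in $K$. We
define an additive map $d:K_0(\CA)\to\BR^S$ by sending a simple object at a
vertex $x$ of colour $s$ to $\omega(x)e_s$.

The inverse twist is given by a distinguished triangle
\begin{equation}
\label{triangle}
\Bs X\to X\to\bigoplus_{L,n}\Hom(X,L[n])^*\otimes L[n]\rightsquigarrow
\end{equation}
where $L$ runs over the simple objects of colour $s$. For such an $L$, we have
$\Bs^{\pm1}L\in\CA_{\{s\}}[\pm1]$. For $L$ simple of another colour,
$\Bs^{\pm1}L$ is in $\CA$. Its composition factors are $L$ and one simple
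object for each neighbour of colour $s$. We deduce the following properties.
\begin{itemize}
\item[(a)] The minimal complexes of $X$ and $\Bs X$ have the same summands of
colours different from $s$.
\item[(b)] $\Bs\CT^{\le0}\subset\CT^{\le0}$ and
$\Bs^{-1}\CT^{\le0}\subset\CT^{\le1}$.
\item[(c)] $\Bs$ acts as $s$ on $\sum_n(-1)^nd(H^nX)$.
\item[(d)] $d(H^0(\Bs H))\ge s\,d(H)$ for $H\in\CA$.
\end{itemize}
Here, (d) follows from (c) because $\Bs H$ has cohomology in degrees $-1$ and
$0$ only.

\subsection{Residues}
\subsubsection{}
Fix $X\in\CT$ and put
$$U=U(X)=\{\beta\in B\mid\beta X\in\CT^{\le0}\}.$$
We have $B^+U=U$ by (b). A \emph{$K$-residue} is a non-empty set of the form
$U\cap B_K\gamma$.

\begin{lemma}
\label{meet}
Let $K$ be spherical.
\begin{itemize}
\item[(i)] Given $\beta,\beta'$ in a $K$-residue $R$, there is $\beta_0\in R$
with $\beta,\beta'\in B_K^+\beta_0$. In particular, $R$ is connected.
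\item[(ii)] $\Delta_K\CA_K=\CA_K[1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I=\{s,t\}\subset K$ and $m=m_{st}$. We first show that
$\Delta_I\CA_I\subset\CA_I[1]$. Orient an $I$-string so that the vertices of
colour $t$ are sources. A representation of this quiver defines a two-term
complex in $\CA$. When there is no simple summand at a source, $\Bt$ acts on it
as the Bernstein--Gelfand--Ponomarev reflection at all the sources. Start from
a simple representation at a vertex of colour $s$ and apply
$\Bt,\Bs,\Bt,\ldots$ in turn. The dimension vector remains a positive root for
$m-1$ steps, since the alternating word of length $m$ unfolds to a reduced
word. So, we remain in $\CA$. As $\Delta_I=\cdots\Bs\Bt\Bs$, we obtain
$\Delta_IL\in\CA_I[1]$ for $L$ simple of colour $s$. The colour $t$ is
symmetric.

Assume now that $\Bs^{-1}\delta$ and $\Bt^{-1}\delta$ are in $U$. Then,
$\Hom(\delta X,L[n])=0$ for $n\le0$ and $L\in\CA_I$ simple, hence for all
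$L\in\CA_I$. Suppose the top cohomology $N$ of $\Delta_I^{-1}\delta X$ is in
degree $n>0$. By (a), we have $N\in\CA_I$. We get a non-zero map from
$\delta X$ to $\Delta_IN[-n]\in\CA_I[1-n]$, which is impossible. So,
$\Delta_I^{-1}\delta\in U$.

Take $\delta\in U$ and $c\in B_K^+$, and consider the finite set of left
divisors $e$ of $c$ with $e^{-1}\delta\in U$. It is closed under left divisors,
and it contains $e\Delta_{\{s,t\}}$ if it contains $e\Bs$ and $e\Bt$. By
Newman's diamond lemma, it has a greatest element $e_0$. For (i), write
$\delta=e\beta=e'\beta'$ with $e,e'\in B_K^+$, take for $c$ a common right
multiple of $e$ and $e'$, and put $\beta_0=e_0^{-1}\delta$.

Taking $c=\Delta_K$ and using (b), we get
$\Delta_K^{-1}\CT^{\le-1}\subset\CT^{\le0}$. Also,
$\Delta_K\CA_K\subset\CT^{\le-1}$, since $\Delta_K\in B^+\Bs$ for all $s\in K$.
So, $\Delta_K[-1]$ preserves the $t$-structure of the triangulated category
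generated by $\CA_K$. This gives (ii).
\end{proof}

\subsubsection{}
\label{phi}
For $\beta\in U$, put $d(\beta)=d(H^0(\beta X))$. If $\beta,\beta'\in U$ are
joined by an edge labelled $s$, then (a) and (d) give
\begin{equation}
\label{edge}
d_t(\beta)=d_t(\beta')\ \text{ for }t\ne s,\qquad
d_s(\beta)+d_s(\beta')\ge\sum_{t\ne s}c_{st}d_t(\beta).
\end{equation}

Let $R$ be a $K$-residue. Suppose given $z\in\BR^S$ which is harmonic on $K$
and agrees outside $K$ with the $d(\beta)$, $\beta\in R$. Put
$\phi(\beta)=d(\beta)-z\in\BR^K$. This function also satisfies (\ref{edge}). We
call $\beta$ \emph{negative} if some coordinate of $\phi(\beta)$ is negative.

A \emph{vertex} of $R$ of type $v\in K$ is a $(K\setminus\{v\})$-residue
contained in $R$. The function $\phi_v$ is constant on it, and this constant is
its \emph{value}. A vertex is \emph{low} if its value is $\le0$.

Suppose $K=K_1\sqcup K_2$, where $K_1$ commutes with $K_2$. By (a), $R$ is the
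product of a $K_1$-residue and a $K_2$-residue. The coordinates of $\phi$ in
$K_i$ depend only on the $i$-th factor, where they form a function of the same
kind as $\phi$.

\subsubsection{}
Assume $K$ is spherical. Let $(\varpi_v)$ be the basis of $(\BR^K)^*$ dual to
$(e_v)$, and let $C$ be the cone it spans. For $\beta\in R$, put
$\Sigma(\beta)=\{\Bw\beta\}_{w\in W_K}\subset R$. We identify $\Bw\beta$ with
the chamber $w^{-1}C$, and its vertex of type $v$ with $w^{-1}\varpi_v$. By (a),
there is a function $f_\beta$ on $(\BR^K)^*$, linear on each chamber, with
$$f_\beta(w^{-1}\varpi_v)=\phi_v(\Bw\beta).$$
It is an analogue of the support functions of the polytopes in \cite{BKT}.

\begin{lemma}
\label{convex}
\begin{itemize}
\item[(i)] $f_\beta$ is convex.
\item[(ii)] If $s\in K$ and $\xi(e_s)\ge0$, then
$f_{\Bs\beta}(s\xi)\ge f_{\Bs\beta}(\xi)=f_\beta(s\xi)$.
\item[(iii)] If the cone $\{f_\beta\le0\}$ is a line, then it is spanned by
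some $\varpi_v$.
\end{itemize}
\end{lemma}

\begin{proof}
The inequality in (\ref{edge}) says that $f_\beta$ is convex across each wall.
This gives (i).

The half-space $\xi(e_s)\ge0$ is the union of the chambers $w^{-1}C$ with
$ws>w$. For those, $\Bw\Bs$ is the lift of $ws$, whence the equality in (ii).
Put $Y=\Bs\beta X$. For $L$ simple of colour $s$ and $n\le0$, we have
$\Hom(Y,L[n])=\Hom(\beta X,\Bs^{-1}L[n])=0$. By (\ref{triangle}) and (b), the
cone of $\Bw\Bs Y\to\Bw Y$ is in $\CT^{\le-1}$. So, this map is onto on $H^0$,
whence the inequality in (ii).

Assume $\{f_\beta\le0\}=\BR\xi$. Put $H=H^0(\beta X)$ and let $N$ be its
largest subobject in $\CA_K$. For $N'\subset N$, define $f'$ as $f_\beta$, with
$H/N'$ in place of $\beta X$. We have $f'\le f_\beta$ by (b). Moreover, $f'$ is
convex and agrees on $C$ with the linear form $\phi(\beta)-d(N')$. This form is
therefore bounded above by $f_\beta$, so it vanishes at $\xi$. Letting $N'$ run
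over a composition series, we find $\xi(e_r)=0$ for every colour $r$ occurring
in $N$. Hence $d_v(N)=0$ for some $v\in K$.

Now, $\Delta_K(H/N)$ is in $\CA$. Otherwise, its lowest cohomology would be an
object of $\CA_K$ in a degree $-n<0$, and Lemma \ref{meet}(ii) would give a
non-zero map from an object of $\CA_K[n-1]$ to $H/N$. Since
$\Delta_KN\in\CA[1]$, we obtain $H^0(\Delta_KH)=\Delta_K(H/N)$. By (c), the
function $f_\beta$ agrees on $-C$ with $\phi(\beta)-d(N)$. So,
$f_\beta(-\varpi_v)=-f_\beta(\varpi_v)$, and one of $\pm\varpi_v$ lies in
$\BR\xi$.
\end{proof}

\begin{lemma}
\label{local}
Let $K$ be spherical.
\begin{itemize}
\item[(i)] Any two negative elements of $R$ are joined by a path of negative
elements of $R$.
\item[(ii)] If $R$ contains a negative element, then so does each low vertex.
\end{itemize}
\end{lemma}

Before the proof, note that (ii) for the sets $K\setminus\{v\}$ implies the
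following statement about $R$.
\begin{itemize}
\item[$(*)$] If two low vertices $y,y'$ meet and $y$ contains a negative
element, then so does $y\cap y'$.
\end{itemize}
This is clear if $y=y'$ or if $y$ has a negative value. If $y$ has value $0$,
apply (ii) to the residue $y$, with the same $z$. Once the Lemma is proved, we
will thus have $(*)$ for affine $K$ as well.

\begin{proof}
The negative elements of $\Sigma(\beta)$ are the chambers meeting the open
convex set $\{f_\beta<0\}$, so they are connected to one another. By Lemma
\ref{convex}(ii), if $\Sigma(\Bs\beta)$ has a negative element, then it has one
in common with $\Sigma(\beta)$. So, for $\beta_0\in R$, every negative element
of $B_K^+\beta_0$ is joined to $\Sigma(\beta_0)$ by negative elements. Now, (i)
follows from Lemma \ref{meet}(i).

\smallskip
We prove (ii) by induction on $|K|$, so we may use $(*)$. Call a vertex
\emph{good} if it contains a negative element.

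Consider first a low vertex $y$ whose type $v$ commutes with all of $K$, and
use the product decomposition of \S\ref{phi}. If some element has a negative
coordinate other than $\phi_v$, then so does an element of $y$. Otherwise, a
vertex of type $v$ has a negative value. For $\gamma\in R$ and $n\ge1$, Lemma
\ref{convex}(ii) and (\ref{edge}) give
$$\phi_v(\Bv^n\gamma)\ge\phi_v(\Bv\gamma)\ge-\phi_v(\gamma).$$
So, the values of two distinct vertices of type $v$ have a non-negative sum.
The vertex with a negative value is therefore $y$, which is good.

In general, choose $\beta_0\in R$ such that $B_K^+\beta_0$ meets the given low
vertex and contains a negative element. Then, $\{f_{\beta_0}<0\}$ is non-empty,
so its closure is $\{f_{\beta_0}\le0\}$. Hence the low vertices of
$\Sigma(\beta_0)$ are good. It remains to pass from $\Sigma(\gamma)$ to
$\Sigma(\Bs\gamma)$.

Let $\xi$ be a low vertex of $\Sigma(\Bs\gamma)$. If $\xi(e_s)\ge0$, it is a
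vertex of $\Sigma(\gamma)$, so it is good. Otherwise, $s\xi$ is low by Lemma
\ref{convex}(ii), and it is good. Suppose there is a path from $s\xi$ to $\xi$
in $\{f_{\Bs\gamma}\le0\}\setminus\{0\}$. Each open face met by this path has a
low vertex. We obtain a sequence of low vertices from $s\xi$ to $\xi$, each
meeting the next, and $\xi$ is good by $(*)$. If there is no such path, the
convex cone $\{f_{\Bs\gamma}\le0\}$ is a line and $s\xi=-\xi$. By Lemma
\ref{convex}(iii), the line is some $\BR\varpi_v$. The equality
$s\varpi_v=-\varpi_v$ forces $v=s$ and forces $s$ to commute with all of $K$.
So, $\xi$ is of the kind treated first.
\end{proof}

\subsection{Connectedness}
\subsubsection{}
For $\beta\in U$, let $z(\beta)$ be the largest subharmonic vector
$\le d(\beta)$. It exists and is $\ge0$, because $0$ is subharmonic and a
bounded supremum of subharmonic vectors is subharmonic. Put
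$$I(\beta)=\{s\mid z_s(\beta)<d_s(\beta)\}\quad\text{and}\quad
h(\beta)=\sum_sz_s(\beta).$$
By maximality, $z(\beta)$ is harmonic on $I(\beta)$, and $I(\beta)$ is
spherical (\S\ref{notation}). So, $z(\beta)$ is determined by $I(\beta)$ and by
its coordinates outside $I(\beta)$, which are sums of weights. It follows that
the \emph{height} $h$ takes finitely many values below any bound.

Let $\beta,\beta'\in U$ be joined by an edge labelled $s$, with
$d_s(\beta)\ge d_s(\beta')$. Then,
\begin{equation}
\label{compare}
z(\beta)\ge z(\beta')\quad\text{and}\quad(\Lambda z(\beta))_s=0.
\end{equation}
Indeed, if $s\notin I(\beta)$, then (\ref{edge}) gives
$2z_s(\beta)=2d_s(\beta)\ge\sum_{t\ne s}c_{st}z_t(\beta)$.

\begin{prop}
\label{connected}
For every $X\in\CT$, any two elements of $U(X)$ are joined by a path in $U(X)$.
\end{prop}

\begin{proof}
A path in $B$ lies in $U(X[n])$ for large $n$. So, it is enough to show that a
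path in $U$ with ends in $U(X[-1])=\{\beta\in U\mid d(\beta)=0\}$ can be
replaced by a path in $U(X[-1])$.

\smallskip
Assume the maximal height on the path is positive. Let $\beta_1,\ldots,\beta_r$
be a maximal run of elements of that height, and let $\beta_0,\beta_{r+1}$ be
its two neighbours. We will join $\beta_0$ to $\beta_{r+1}$ through elements of
smaller height.

By (\ref{compare}), the $z(\beta_i)$ for $1\le i\le r$ are all equal to one
vector $z$. The set $K=\{s\mid(\Lambda z)_s=0\}$ contains the corresponding
$I(\beta_i)$, and the labels of all edges from $\beta_0$ to $\beta_{r+1}$. So,
$\beta_0,\ldots,\beta_{r+1}$ lie in a $K$-residue $R$, and we are in the
setting of \S\ref{phi}. The elements $\beta_0$ and $\beta_{r+1}$ are negative,
since their height is smaller.

Call $\beta\in R$ \emph{tame} if $\{s\mid\phi_s(\beta)>0\}$ is spherical. All
of $\beta_0,\ldots,\beta_{r+1}$ are tame. If $\beta$ is tame, then
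$\max(z(\beta)-z,0)$ is subharmonic with spherical support, so $z(\beta)\le z$.
Hence tame negative elements have smaller height, and it suffices to find a
path of such elements.

Decompose $R$ as a product over the connected components of $K$. An element is
tame if all its factors are tame, and negative if one of them is negative. Keep
one negative factor of $\beta_0$ fixed, and move the other factors along the
projections of the path. If $\beta_{r+1}$ is negative in one of those other
factors, we finish by moving the first factor along its projection. Otherwise,
we are reduced to the case where $K$ is connected.

In that case, $z$ is non-zero on $K$, because $d\ge0$ and there is a negative
element. If $K$ is not spherical, pairing $\Lambda z$ with the positive
eigenvector of $\Lambda_K$ shows that $\mu=0$. So, $K$ is spherical or affine,
and all negative elements are tame. If $K$ is spherical, we conclude by Lemma
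\ref{local}(i).

Let $K$ be affine. Two tame elements joined by an edge labelled $s$ share a low
vertex. For if $\phi_t>0$ for all $t\in K\setminus\{s\}$, then $\phi_s\le0$ at
both elements, contradicting (\ref{edge}). So, there is a sequence of low
vertices, each meeting the next, from a vertex of $\beta_0$ with negative value
to a vertex of $\beta_{r+1}$ with negative value. By $(*)$, consecutive
vertices share a negative element. The negative elements of a low vertex are
connected to one another, by Lemma \ref{local}(i) if its value is $0$ and by
Lemma \ref{meet}(i) otherwise. This gives the required path.

\smallskip
After finitely many replacements, $h$ vanishes on the path. Then, $I(\beta)$ is
the support of $d(\beta)$, and $\Delta_{I(\beta)}\beta\in U(X[-1])$ by Lemma
\ref{meet}(ii). Consider an edge $\beta,\beta'$ of the path, labelled $s$, with
$d(\beta)\ge d(\beta')$. By (\ref{edge}), either $s\in I(\beta)$ or $s$
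commutes with $I(\beta)$. So, $K=I(\beta)\cup\{s\}$ is spherical, and it
contains $I(\beta')$. The elements $\Delta_{I(\beta)}\beta$ and
$\Delta_{I(\beta')}\beta'$ lie in one $K$-residue of $U(X[-1])$, which is
connected. Since $I(\beta)$ is empty at the two ends of the path, we are done.
\end{proof}

\begin{cor}
\label{frame}
Assume $m_{os}=\infty$ for all $s\ne o$. If $\beta\in B_{S\setminus\{o\}}$ and
$\beta P_{x_o}\simeq P_{x_o}$, then $\beta=1$.
\end{cor}

\begin{proof}
Put $B'=B_{S\setminus\{o\}}$. The set $U(P_{x_o}[-1])$ contains $\Bo$ and
$\Bo\beta$, and it does not meet $B'$, by (a). In $B=\langle\Bo\rangle*B'$, the
normal form of an element ends with a syllable in $B'$, possibly trivial. This
syllable is constant along a path avoiding $B'$. So, $\beta=1$ by Proposition
\ref{connected}.
\end{proof}

\section{The $2$-braid group}
\label{refl}

Let $V$ be a finite dimensional vector space over $k$. We grade $A=k[V]$ with
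$V^*$ in degree $2$, and we write $Q$ for its field of fractions. Let $\Pic(A)$
be the group of isomorphism classes of invertible objects in the bounded
homotopy category of finitely generated graded $(A,A)$-bimodules. For
$g\in GL(V)$, let $A_g$ be $A$ with the right action twisted by $g$. We often
write tensor products of bimodules by juxtaposition.

\subsection{Braid relations}
\subsubsection{}
\label{real}
Given non-zero $\alpha_s\in V^*$ and $\alpha_s^\vee\in V$ with
$\alpha_s(\alpha_s^\vee)=2$, we have a \emph{reflection}
$s(\xi)=\xi-\xi(\alpha_s^\vee)\alpha_s$. Put
$$\partial_s(a)=\frac{a-s(a)}{\alpha_s},\qquad a_{st}=\partial_s(\alpha_t),
\qquad F_s=(A\otimes_{A^s}A\to A),$$
where the map is the multiplication and $A$ is in cohomological degree $1$. The
complex $F_s$ has an inverse of the form $A\to A\otimes_{A^s}A(2)$, as in
\cite[Lemma 3.3]{Rou}.

Let $\Psi_m$ be the minimal polynomial of $4\cos^2(\pi/m)$ over $\BQ$. A
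\emph{realization} of a Coxeter system $(W,S)$, with $S$ finite, is an action
of $W$ on $V$ given by such formulas, where
\begin{equation}
\label{abe}
a_{st}=a_{ts}=0\ \text{ if }m_{st}=2,\qquad
\Psi_{m_{st}}(a_{st}a_{ts})=0\ \text{ if }2<m_{st}<\infty.
\end{equation}
This is Abe's condition on two-coloured quantum binomial coefficients
\cite[Assumption 1.1]{Abe2}, cf \cite[\S3]{Ha}.

A Bott--Samelson bimodule $M$ is a shifted product of bimodules
$A\otimes_{A^s}A$. The space $Q\otimes_AM$ has a natural decomposition indexed
by $W$. The \emph{Hecke category} $\CH$ has as objects the summands of sums of
these bimodules, and as morphisms the bimodule maps respecting the
decompositions. If $W$ acts faithfully, all bimodule maps do so. We use two
known results.
\begin{itemize}
\item The category $\CH$ categorifies the Hecke algebra, and Soergel's Hom
formula holds: graded Hom spaces are free over $A$, with graded rank given by
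the standard pairing on the Hecke algebra \cite{Abe1,Abe2}.
\item The $F_s$ satisfy the braid relations in $K^b(\CH)$.
\end{itemize}
The second is a statement in rank two. There, a rescaling of one root makes the
realization balanced, $\CH$ is the diagrammatic category of \cite{EW} by
\cite{Abe2,Ha}, and the relations are proved in \cite[\S6]{ARV}.

\subsubsection{}
For the rest of \S\ref{refl}, the characteristic of $k$ is not $2$ and $S$ is a
set of reflections in $GL(V)$. Let $m_{st}$ be the order of $st$. We denote by
$W$ and $B_S$ the Coxeter group and the braid group of the matrix $(m_{st})$.
The subgroup $G$ of $GL(V)$ generated by $S$ is a quotient of $W$.

We call $S$ \emph{hermitian} if, for some choice of the roots, there are a
subfield $k_0$ containing the $a_{st}$, an involution
$\lambda\mapsto\bar\lambda$ of $k_0$ (possibly trivial) and elements
$n_s\in k_0^\times$ such that
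$$n_sa_{st}=\overline{n_ta_{ts}}\quad\text{for all }s,t\in S.$$
This holds for any set of reflections in non-isotropic vectors for a symmetric
or hermitian form on $V$ or on $V^*$. The form may be degenerate.

\emph{We assume from now on that $S$ is hermitian.} For $g=s_1\cdots s_n$, the
scalar $\partial_s(g\alpha_t)$ is the sum of the
$(-1)^ra_{ss_{i_1}}a_{s_{i_1}s_{i_2}}\cdots a_{s_{i_r}t}$ over all
$i_1<\cdots<i_r$. Therefore
\begin{equation}
\label{herm}
n_s\,\partial_s(g\alpha_t)=\overline{n_t\,\partial_t(g^{-1}\alpha_s)}
\quad\text{for }g\in G.
\end{equation}

\begin{lemma}
\label{order}
Let $s\ne t$, write $a_{st}a_{ts}=(q+q^{-1})^2$ and put
$[n]=q^{n-1}+q^{n-3}+\cdots+q^{1-n}$. Then, $m_{st}$ is the least $n\ge1$ with
$[n]=0$, and it is infinite if there is no such $n$.
\end{lemma}

\begin{proof}
If $q^2\ne1$, then $V^*$ is the direct sum of the plane spanned by
$\alpha_s,\alpha_t$ and of a fixed subspace. On the plane, $st$ has eigenvalues
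$q^{\pm2}$. It is diagonalizable, since $q^2=-1$ forces $a_{st}=a_{ts}=0$. So,
$m_{st}$ is the order of $q^2$. If $q^2=1$, then $[n]=\pm n$. In that case,
$st\ne1$ is unipotent and $st-1$ has rank at most $2$, so $(st-1)^3=0$. The
order of $st$ is then $p$ in characteristic $p\ge3$, and it is infinite in
characteristic $0$.
\end{proof}

It follows that (\ref{abe}) holds, so $\Bs\mapsto F_s$ extends to a morphism
$$B_S\to\Pic(A),\quad\beta\mapsto F_\beta.$$
The rigidification of \cite[\S3.3]{Rou} uses only this morphism and the
quasi-isomorphisms $A_s(-2)\to F_s$. It provides a strict rigid monoidal
category $\CB_S$, whose decategorification is the image of $B_S$ in $\Pic(A)$.

\subsection{Negligible morphisms}
Here, $k$ is algebraically closed. We adapt the semisimplification of tensor
categories \cite{BC,EO}, using traces computed at the generic point.

\subsubsection{}
For $s,t\in S$, let $E_{st}$ be the $(A^s,A^t)$-bimodule $A(1)$. Let $\CM_{st}$
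be the category of summands of finite sums of shifts of products
$E_{ss_1}E_{s_1s_2}\cdots E_{s_nt}$, with all bimodule maps of degree $0$. It
is a Krull--Schmidt category, and $A^s\in\CM_{ss}$.

Let $P=A\otimes_{A^s}M$ with $M\in\CM_{st}$. Since
$Q\otimes_{A^s}A\simeq Q\otimes_A(A\oplus A_s)$, we have a decomposition
$$P_Q:=Q\otimes_AP\otimes_{A^t}A=\bigoplus_{g\in G}P_g,$$
where $pa=g(a)p$ for $p\in P_g$ and $a\in A$. For an endomorphism $u$ of the
$(A,A^t)$-bimodule $P$, of any degree, let $\theta_g(u)\in Q$ be its trace on
$P_g$. Put
$$\Theta(u)=\sum_g\det(g)\,g^{-1}(\theta_g(u)).$$

Let $f$ be an endomorphism of $M$, and put $\tau_g(f)=\theta_g(1\otimes f)$.
The actions of $s$ on the factor $Q$ and of $t$ on the last factor $A$ give
$\tau_{sg}(f)=s(\tau_g(f))$ and $\tau_{gt}(f)=\tau_g(f)$. In particular,
\begin{equation}
\label{zero}
\Theta(1\otimes f)=0.
\end{equation}
If $f$ has degree $0$, then it is algebraic over $k$, so $\tau_g(f)\in k$. We
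then put
$$\tr(f)=\sum_g\det(g)\tau_g(f)\,g^{-1}\alpha_s\in k\alpha_t,\qquad
\tr'(f)=\sum_g\det(g)\tau_g(f)\,g\alpha_t\in k\alpha_s.$$
We have $\tr(f)=\Theta(\alpha_s\otimes f)$. Exchanging left and right actions
exchanges $\tr$ and $\tr'$.

A morphism $f:M\to N$ of $\CM_{st}$ is \emph{negligible} if $\tr(hf)=0$ for all
$h:N\to M$. The identity of $A^s$ is not negligible, as its trace is
$2\alpha_s$.

\begin{prop}
\label{ideal}
A morphism is negligible if and only if none of its components between
indecomposable summands is an isomorphism between objects with $\tr(\id)\ne0$.
Negligible morphisms are stable under tensor product on both sides.
\end{prop}

\begin{proof}
An endomorphism of an indecomposable object is the sum of a scalar and of a
nilpotent map, and the $\tau_g$ vanish on nilpotent maps. This gives the first
assertion, and its analogue for $\tr'$. The $\tau_g(\id)$ are integers, so
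(\ref{herm}) shows that $\partial_t(\tr(\id))=0$ if and only if
$\partial_s(\tr'(\id))=0$. Hence $\tr$ and $\tr'$ define the same negligible
morphisms. By symmetry, it is enough to show that $E_{rs}f$ is negligible when
$f:M\to N$ is negligible.

Let $P=A\otimes_{A^s}M$ and let $u$ be an endomorphism of $P$ of degree $0$
which is only $(A^r,A^t)$-linear. Then, $\alpha_ru+u\alpha_r$ is $A$-linear,
and we claim that
\begin{equation}
\label{partial}
\tr(u)=\Theta(\alpha_ru+u\alpha_r).
\end{equation}
On $P_Q$, write $u=u'+u''$, with $u'$ linear over $Q$ and $u''$ semilinear for
$r$. We have $\alpha_ru+u\alpha_r=2\alpha_ru'$. The space $Q\otimes_{Q^r}P_Q$
is the sum of $P_Q$ and of its twist by $r$. These summands are preserved by
$u'$ and exchanged by $u''$. So,
$\tau_g(u)=\theta_g(u')+r(\theta_{rg}(u'))$. Each of these two terms
contributes $\Theta(\alpha_ru')$ to
$\tr(u)=\sum_g\det(g)g^{-1}(\alpha_r\tau_g(u))$. This proves (\ref{partial}).

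Now, let $h:E_{rs}N\to E_{rs}M$. Write
$\alpha_rh+h\alpha_r=1\otimes h_0+\alpha_s\otimes h_1$, where $h_0,h_1:N\to M$
have degrees $2$ and $0$. By (\ref{partial}) and (\ref{zero}),
$$\tr(h\circ E_{rs}f)=\Theta(1\otimes h_0f+\alpha_s\otimes h_1f)
=\tr(h_1f)=0.\qedhere$$
\end{proof}

We write $\bar\CM_{st}$ for the quotient of $\CM_{st}$ by the negligible
morphisms.

\subsubsection{}
\label{TL}
Let $s\ne t$ and $m=m_{st}$. Consider the maps
$$\eps:E_{st}E_{ts}\to A^s,\ a\otimes b\mapsto\partial_s(ab),\qquad
A^s\to E_{st}E_{ts},\ 1\mapsto\tfrac12(\alpha_t\otimes1+1\otimes\alpha_t),$$
and those with $s$ and $t$ exchanged. They make $E_{st}$ and $E_{ts}$
biadjoint, with circle values $a_{st}$ and $a_{ts}$. So, they define a functor
from the two-coloured Temperley--Lieb category \cite{El}.

The two-coloured quantum numbers are non-zero multiples of the $[n]$. By Lemma
\ref{order}, the Jones--Wenzl projectors on $n$ strands exist for $n<m$. Let
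$J_n$ be the image of the projector on the alternating product
$\cdots E_{st}E_{ts}$ of $n$ factors. Writing $E$ for $E_{st}$ or $E_{ts}$, we
have
\begin{equation}
\label{JW}
J_0=A^s,\qquad EJ_0=J_1,\qquad EJ_n\simeq J_{n-1}\oplus J_{n+1}
\quad(1\le n\le m-2).
\end{equation}
These decompositions hold in the idempotent completion of the Temperley--Lieb
category. There, the $J_n$ have only scalar endomorphisms and no non-zero maps
to one another.

\begin{lemma}
\label{negl}
Let $s,t,u\in S$ be distinct. The following are negligible:
\begin{itemize}
\item[(i)] all maps $A^s(-n)\to A^s$ and $E_{st}(-n)\to E_{st}$ with $n>0$
\item[(ii)] the multiplication $E_{st}E_{tu}\to E_{su}(1)$
\item[(iii)] the map $E_{st}E_{ts}\to A^s(2)$, $a\otimes b\mapsto ab+s(ab)$
\item[(iv)] the identity of $J_{m-1}$, if $m=m_{st}$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
Since $A^t\not\subset Q^s$, the field $Q$ is spanned over $Q^s$ by $A^t$. So,
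the endomorphism ring of $E_{st}$ embeds in $Q$, and $E_{st}$ is
indecomposable. Now, (i) follows from Proposition \ref{ideal}. For (ii) and
(iii), it is enough to show that the maps have no section.

For degree reasons, a section would send $1$ to a non-zero multiple of
$1\otimes1$. Compose it with the map $A\otimes_{A^t}A\to A$,
$a\otimes b\mapsto a\,t(b)$. In case (iii), we find that $t$ fixes $A^s$, so
$t=s$. In case (ii), we obtain an $A^s$-linear map $A\to A$ which agrees with
$t$ on $A^u$. Its $Q^s$-linear extension to $Q$ is multiplicative, since $A^u$
spans $Q$. So, it is $1$ or $s$. It follows that $t$ or $st$ lies in $\{1,u\}$,
and taking determinants gives $t=u$ or $t=s$. In both cases we have a
contradiction.

For (iv), note that $V$ is a faithful realization of the dihedral group
$D=\langle s,t\rangle$. Induce $J_{m-1}$ to an $(A,A)$-bimodule. By (\ref{JW}),
its class is, up to shift, the Kazhdan--Lusztig element of the longest element
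of $D$. By the Hom formula, its endomorphisms of degree $0$ are scalars. So,
$J_{m-1}$ is indecomposable. Its trace is a sum
$\sum_{g\in D}\det(g)g^{-1}\alpha$, with $\alpha$ a root. The sum of the powers
of $st$ kills $\alpha_s$ and $\alpha_t$: this is clear if $q^2\ne1$, and for
$q^2=1$ this sum is $(st-1)^{p-1}$, while $(st-1)^2$ kills the two roots. So,
the trace vanishes.
\end{proof}

\subsection{Faithfulness}
\subsubsection{}
\label{quotient}
Assume $k$ is algebraically closed and $S$ is finite, and fix $o\in S$. Write
$\Ind_s=A\otimes_{A^s}-$, and $\Res_s$ for the restriction to $A^s$. Let $\CP$
be the category of $(A,A^o)$-bimodules given in the form
$\bigoplus_s\Ind_sM_s$, with $M_s\in\CM_{so}$. Let $\bar\CP$ be its quotient by
the maps $f$ such that all the $\Res_sf$ are negligible.

We have $\Res_s\Ind_tM=E_{st}M(-1)$. By Proposition \ref{ideal}, the adjoint
pair $(\Ind_s,\Res_s)$ descends to $\bar\CM_{so}$ and $\bar\CP$. It follows
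that the $F_s^{\pm1}$ act on $K^b(\bar\CP)$, and that homotopy equivalences
between their products induce isomorphisms of functors.

Let $s\ne t\ne u$. Consider maps $b:\Ind_sM\to\Ind_tM'(1)$ and
$b':\Ind_tM'\to\Ind_uM''(1)$ in $\bar\CP$, with adjoints $i:M\to E_{st}M'$ and
$i':M'\to E_{tu}M''$. The adjoint of $b'b$ is $(E_{st}i')\,i$ followed by the
multiplication. Using $2a=a+s(a)+\alpha_s\partial_s(a)$ and Lemma \ref{negl},
we obtain
\begin{equation}
\label{comp}
b'b=\begin{cases}
0&\text{if }u\ne s,\\
\frac12\alpha_s\otimes\bigl((\eps M'')(E_{st}i')\,i\bigr)&\text{if }u=s.
\end{cases}
\end{equation}
By Lemma \ref{negl}(i), we also have $V^*\cdot b=0$, and $\alpha_s^2$ acts by
zero on $\Ind_sM$.

These relations show that there is a functor
$\pi_s:\bar\CP\to\bar\CM_{so}$ sending $\bigoplus_t\Ind_tM_t$ to $M_s$. It
sends a map whose $(s,s)$-entry is $1\otimes h_0+\alpha_s\otimes h_1$ to $h_0$.

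\subsubsection{}
Let $\Gamma$ and $\CZ$ be attached to $(W,S)$ and $o$ as in \S\ref{twists}. We
define $M_x\in\bar\CM_{so}$ for each vertex $x$ of colour $s$. Put
$M_{x_o}=A^o$. Along a string $x_1,x_2,\ldots$ attached at $x_1$, put
$M_{x_j}=J_{j-1}M_{x_1}$. Such products of Jones--Wenzl projectors appear in
\cite{EL}. Here, they need not be indecomposable or pairwise non-isomorphic.

Let $y$ have colour $t$ and let $s\ne t$. By (\ref{JW}), Lemma \ref{negl}(iv)
and Proposition \ref{ideal}, we have an isomorphism in $\bar\CM_{so}$
\begin{equation}
\label{fusion}
(i_{yx}):\bigoplus_xM_x\xrightarrow{\sim}E_{st}M_y,
\end{equation}
where $x$ runs over the neighbours of $y$ of colour $s$. If $M_y$ were zero,
the same would hold at its neighbours, and eventually at $x_o$. So, all the
$M_y$ are non-zero.

\begin{prop}
\label{functor}
There is a graded functor $\Phi:\CZ\to\bar\CP$ with $\Phi(P_x)=\Ind_sM_x$ for
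$x$ of colour $s$, such that the $\pi_s\Phi$ kill the $b_{yx}$ and the
$\ell_x$, and such that $\Phi T_s\simeq F_s[1]\,\Phi$ on $K^b(\CZ)$.
\end{prop}

\begin{proof}
Let $b'_{yx}$ be adjoint to $i_{yx}$. Take neighbours $x,x'$ of a vertex $y$,
with $x$ of colour $s$. If $x'$ has another colour, then $b'_{x'y}b'_{yx}=0$ by
(\ref{comp}). Otherwise, the three vertices lie on one string. The map
$(\eps M_{x'})(Ei_{x'y})$ then comes from a Temperley--Lieb morphism
$EJ_n\to J_{n\pm1}$, which is non-zero by adjunction. So, it is a non-zero
multiple of the projection on $M_{x'}$ in (\ref{fusion}). By (\ref{comp}), the
product $b'_{x'y}b'_{yx}$ vanishes for $x'\ne x$, and it is a non-zero scalar
times $\alpha_s$ for $x'=x$.

Put $\Phi(\ell_{x_o})=\alpha_o$ and proceed away from $x_o$. Given an edge from
$x$ to a new vertex $y$, put $\Phi(b_{xy})=b'_{xy}$. Take for $\Phi(b_{yx})$
the multiple of $b'_{yx}$ such that $\Phi(b_{xy})\Phi(b_{yx})=\Phi(\ell_x)$,
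and put $\Phi(\ell_y)=\Phi(b_{yx})\Phi(b_{xy})$. The relations of $\CZ$ hold by
the above and \S\ref{quotient}. The assertion on $\pi_s\Phi$ is clear.

For $P\in\CZ$, adjunction gives a natural map
$$\bigoplus_{x\text{ of colour }s}M_x\otimes\Hom^\bullet(P_x,P)\to
\Res_s\Phi(P).$$
For $P=P_y$ of colour $s$, it is the decomposition of $\Ind_sM_y$ as
$M_y\oplus\alpha_sM_y$. For the other colours, it is (\ref{fusion}), up to
non-zero scalars. So, it is an isomorphism. Applying $\Ind_s$, we identify the
image under $\Phi$ of the map defining $T_s(P)$ with the multiplication
$A\otimes_{A^s}\Phi(P)\to\Phi(P)$, naturally in $P$.
\end{proof}

\subsubsection{}
We can now prove the main result.

\begin{thm}
\label{main}
Let $k$ be a field of characteristic not $2$ and let $S\subset GL(V)$ be a
hermitian set of reflections. Then, $B_S\to\Pic(A)$ is injective, that is, the
decategorification of $\CB_S$ is $B_S$.

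More precisely, if $F_\beta\simeq A_g(j)[i]$ for some $g\in GL(V)$ and
$i,j\in\BZ$, then $\beta=1$, $g=1$ and $i=j=0$.
\end{thm}

\begin{proof}
Write $F_\beta$ as a product of complexes $F_s^{\pm1}$. One of its terms is
$A$, and the others have the form $A\otimes_{A^s}M$. On
$A\otimes_{A^s}M\otimes_Ak$, the kernel of $\alpha_s$ is contained in its
image. So, $A$ is not a summand of $A\otimes_{A^s}M$, and it survives in the
minimal complex of $F_\beta$. This gives $g=1$ and $j=0$. It remains to show
that $\beta=1$.

We may assume $S$ is finite. We adjoin a generic reflection $o$ as follows.
Replace $k$ by an algebraic closure of
$k(\lambda_s,\bar\lambda_s)_{s\in S}$, where the $\lambda_s$ and
$\bar\lambda_s$ are indeterminates. Adjoin them to $k_0$ and let the involution
exchange them. Replace $V^*$ by $V^*\oplus ke$, with $S$ acting trivially on
$e$. These base changes preserve the isomorphism $F_\beta\simeq A[i]$. Put
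$$\alpha_o=e+\sum_{t\in S}\lambda_t\alpha_t,\qquad
\partial_o(\xi)=\sum_{t\in S}\bar\lambda_tn_t\partial_t(\xi)
\ \text{ for }\xi\in V^*,$$
and choose $\partial_o(e)$ so that $\partial_o(\alpha_o)=2$. Then,
$S\cup\{o\}$ is hermitian, with $n_o=1$. For $s\in S$, the polynomial
$a_{so}a_{os}$ is not constant, because $a_{ss}=2$. So, $m_{so}=\infty$ by
Lemma \ref{order}.

Apply Proposition \ref{functor} to $S\cup\{o\}$. Let $\beta'$ be the image of
$\beta$ under the automorphism $\Bs\mapsto\Bs^{-1}$ of $B_S$, and let $Y$ be
the minimal complex of $\beta'P_{x_o}$. Then, $\Phi(Y)$ is isomorphic to a
shift of $F_\beta\Phi(P_{x_o})$, hence to a shift of $\Ind_oA^o$. So,
$\pi_s\Phi(Y)$ is contractible for $s\ne o$. Its differential vanishes, because
$Y$ is minimal. Its terms are therefore zero. Since the $M_x$ are non-zero, all
summands of $Y$ have colour $o$. By property (a), we have $Y=P_{x_o}$, and
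Corollary \ref{frame} gives $\beta'=1$.
\end{proof}

\begin{rem}
\label{open}
The hermitian condition enters in Lemma \ref{order} and in the comparison of
the two traces in Proposition \ref{ideal}. That comparison fails for a pair of
reflections with $a_{st}=0\ne a_{ts}$. We have neither a proof of Theorem
\ref{main} for arbitrary sets of reflections nor a counterexample. Theorem
\ref{hecke} below gives injectivity without this condition, and in all
characteristics, when $V$ is a faithful realization of $W$.
\end{rem}

\section{Applications}
\label{appl}

\subsection{Coxeter groups and virtual braids}
Here, the characteristic of $k$ is not $2$.

\subsubsection{}
Let a Coxeter system $(W,S)$ act on $V$, in such a way that $S$ acts through a
hermitian set of reflections. The order $m'_{st}$ of $st$ on $V$ divides
$m_{st}$ when the latter is finite. So, the $F_s$ satisfy the relations of
$B_W$.

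\begin{cor}
The morphism $B_W\to\Pic(A)$ is injective if and only if all the subgroups
$\langle s,t\rangle$, for $s,t\in S$, act faithfully on $V$. In particular,
\cite[Conjecture 3.8]{Rou} holds.
\end{cor}

\begin{proof}
If $m'_{st}=m_{st}$ for all $s,t$, this is Theorem \ref{main}. If
$m'_{st}<m_{st}$, then $F_s$ and $F_t$ satisfy the braid relation of length
$m'_{st}$, which fails in $W$, hence in $B_W$. Finally, the reflection
representation has a symmetric matrix $(a_{st})$.
\end{proof}

\subsubsection{}
Let $S$ be a hermitian set of reflections, normalized by a subgroup $H$ of
$GL(V)$. We have $A_hF_sA_{h^{-1}}\simeq F_{hsh^{-1}}$ for $h\in H$. So,
Theorem \ref{main} gives

\begin{cor}
\label{semidirect}
The $F_s$, the $A_h$ and the two shifts generate a subgroup of $\Pic(A)$
isomorphic to $(B_S\rtimes H)\times\BZ^2$.
\end{cor}

Let $V=k^n$ and $s_i=(i,i+1)$. Let $VB_n$ be the virtual braid group, with
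classical generators $\sigma_i$ and virtual generators $\zeta_i$. Thiel
\cite{Th} introduced the morphism $VB_n\to\Pic(A)$ given by
$\sigma_i\mapsto F_{s_i}$ and $\zeta_i\mapsto A_{s_i}$.

\begin{cor}
The kernel of $VB_n\to\Pic(A)$ is the normal closure of the commutators
$[\sigma_i,\zeta_i]$.
\end{cor}

\begin{proof}
These commutators are in the kernel. Identify $\mathfrak S_n$ with the subgroup
generated by the $\zeta_i$. In the quotient by the commutators, the element
$w\sigma_iw^{-1}$, for $w\in\mathfrak S_n$, depends only on the transposition
$ws_iw^{-1}$. Any two transpositions are simultaneously conjugate to simple
ones. So, the quotient receives a surjection from $B_S\rtimes\mathfrak S_n$,
where $S$ is the set of all transpositions. The composite map to $\Pic(A)$ is
injective by Corollary \ref{semidirect}.
\end{proof}

\subsection{Hecke categories}
A generic matrix $(a_{st})$ satisfying (\ref{abe}) is hermitian, for an
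involution exchanging indeterminates. This allows us to reach all realizations
by deformation.

\begin{thm}
\label{hecke}
For every realization of $(W,S)$ over any field, the morphism from $B_W$ to the
group of isomorphism classes of invertible objects of $K^b(\CH)$ is injective.
If $W$ acts faithfully on $V$, then $B_W\to\Pic(A)$ is injective.
\end{thm}

\begin{proof}
The second assertion follows from the first. Assume $F_\beta\simeq A$ in
$K^b(\CH)$. We may assume $k$ is algebraically closed, and we may add a trivial
summand to $V$. Let $\CO$ be a complete discrete valuation ring of
characteristic $0$, with maximal ideal $\mathfrak m$ and residue field $k$,
over which the polynomials $\Psi_{m_{st}}(x^2)$ split for $2<m_{st}<\infty$.

We lift $(a_{st})$ to a matrix $(\tilde a_{st})$ over $\CO$. Put
$\tilde a_{ss}=2$, and $\tilde a_{st}=0$ if $m_{st}=2$. If $2<m_{st}<\infty$,
lift $a_{st}a_{ts}$ to a root $\rho$ of $\Psi_{m_{st}}$, and choose lifts with
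$\tilde a_{st}\tilde a_{ts}=\rho$. This is done by division if one entry is
non-zero, and with a square root of $\rho$ otherwise. We can still multiply
these two lifts by $u$ and $u^{-1}$, for $u\in1+\mathfrak m$. If
$m_{st}=\infty$, the lifts are arbitrary.

Take one entry from each pair with $2<m_{st}<\infty$, and both entries from
each pair with $m_{st}=\infty$. Since $\mathfrak m$ is uncountable, we can
arrange that these are algebraically independent over $\BQ$. The field
generated by the $\tilde a_{st}$ then has an involution
$\tilde a_{st}\mapsto\tilde a_{ts}$.

Lift $V$, the roots and the coroots arbitrarily to $\CO$. Enlarge $\CO$ by a
square root $\pi$ of a uniformizer, and add to $V^*$ new basis vectors $\xi_t$,
for $t\in S$. Replace $\alpha_t$ by $\alpha_t+\pi\xi_t$ and put
$$\xi_t(\alpha_s^\vee)=\pi^{-1}\bigl(\tilde a_{st}-\alpha_t(\alpha_s^\vee)\bigr)
\in\pi\CO,$$
where the right hand side uses the old $\alpha_t$. The resulting reflections
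have matrix $(\tilde a_{st})$. They reduce to the given realization plus a
trivial summand. Over the field of fractions $k'$ of $\CO$, they are distinct
and form a hermitian set. Their products have orders $m_{st}$, by Lemma
\ref{order}.

The Bott--Samelson bimodules and the complexes $F_s^{\pm1}$ are defined over
$\CO$, compatibly with reduction. For two such bimodules, let $\Hom_\CO$ be the
lattice of morphisms of degree $0$ in the Hecke category over $k'$ which
preserve the $\CO$-forms. The decompositions indexed by $W$ are defined once
the $w(\alpha_s)$ are inverted, and these have non-zero reductions. So, we have
an injective reduction map $\Hom_\CO\otimes k\to\Hom_\CH$. It is bijective, by
the Hom formula over $k'$ and over $k$.

The bounded complex of free $\CO$-modules $\Hom_\CO^\bullet(A,F_\beta)$ thus
has a reduction with cohomology $k$, in degree $0$. So, it is homotopy
equivalent to $\CO$, and the equivalence $A\to F_\beta$ lifts to a map of
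complexes over $\CO$. The endomorphism complex of its cone has an acyclic
reduction, so it is acyclic by Nakayama's Lemma. Hence $F_\beta\simeq A$ over
$k'$, and $\beta=1$ by Theorem \ref{main}.
\end{proof}

\end{document}
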